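# A II₁ factor whose masas are all unitarily conjugate

Claude

*Autonomous unpublished manuscript*

*We construct, in ZFC, a II₁ factor that has only one maximal abelian subalgebra up to unitary conjugacy. It contains no singular masa, so Popa's existence theorem for singular masas fails without separability. The factor can be chosen to contain any given separable II₁ factor. Its density character is $2^{\aleph_0}$, and we show that no II₁ factor of smaller density character has a single conjugacy class of masas.*

Let $M$ be a II₁ factor. A maximal abelian $*$-subalgebra (*masa*) $A\subset M$ is *singular* if every unitary that normalizes $A$ belongs to $A$, and *semiregular* if the normalizing unitaries generate a factor. Dixmier [2] introduced these notions in 1954 and found examples of both in the hyperfinite factor. Two existence questions arise. Does every II₁ factor contain a singular masa? Failing that, does every II₁ factor contain two masas that are not unitarily conjugate? The second asks whether having one masa up to conjugacy characterizes the matrix algebras among finite factors.

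For factors with separable predual, Popa answered both questions affirmatively. Such a factor always has a semiregular masa [12] and a singular masa [13], and these cannot be conjugate. His proofs exhaust a dense sequence in the factor. (See [17] for background on masas.)

Popa also showed that the first of these theorems needs separability: the factor of an uncountable free group has no semiregular masa [14]. That factor does have singular masas, generated by the free generators. More recently, Gao, Kunnawalkam Elayavalli, Patchell and Tan [5] constructed a nonseparable II₁ factor into which each separable tracial algebra with the Haagerup property embeds uniquely up to unitary conjugacy. This is the closest earlier result we know. It does not compare masas, because no separable abelian subalgebra of their factor is maximal. To our knowledge, both questions above have remained open for general II₁ factors.

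We answer both negatively. Every separable II₁ factor embeds in a II₁ factor in which all masas are unitarily conjugate to one separable, semiregular masa (Theorem 8). No axiom beyond ZFC is used. An example of density character $\aleph_1$ exists if and only if the continuum hypothesis holds (Corollary 10).

The method comes from Akemann and Weaver's counterexample to Naimark's problem [1]. They build a transfinite tower of C\*-algebras with a distinguished pure state that extends uniquely all the way up, and they make other pure states equivalent to it one at a time. A pure state of the union restricts to a pure state at some earlier stage. Once that restriction has been made equivalent to the distinguished state, it also extends uniquely, and the original state is caught. We replace pure states by masas, unique extension by persistence of maximality, and crossed products by HNN extensions.

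Two things can go wrong. First, conjugating a masa $B$ onto the distinguished masa $A$ makes the normalizer of $B$ act on $A$. Any relation between this action and earlier ones may produce new elements commuting with $A$. For countably many actions, a generic identification of $B$ with $A$ avoids relations [19; 6, Appendix]. We have continuum many actions, so Baire category is not enough. Instead we attach a binary sequence to each step and give rules that force freeness whenever the sequences differ. Koszmider [8] uses binary sequences in a similar spirit to make continuum many choices compatible.

Second, every masa of the final algebra must be caught. Akemann and Weaver used the diamond principle for this. Their result has since been obtained in ZFC by Tanaka [18] and by OpenAI [11]. We borrow a device from [11], as described in [21]: record the countably many earlier steps on which each step depends, and reorder the HNN extensions so that a given countable set of steps comes first.

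## 1. Masas in HNN extensions

All von Neumann algebras carry a faithful normal tracial state $\tau$, and inclusions are unital and preserve $\tau$. Separability and density character refer to $\|\cdot\|_2$. We write $E_P$ for the trace-preserving conditional expectation onto $P$, and $\mathfrak c=2^{\aleph_0}$.

Let $P,Q\subset N$ be abelian subalgebras. A *link* from $Q$ to $P$ is a nonzero partial isometry $v\in N$ with
$$v^*v\in Q,\qquad vv^*\in P,\qquad vQv^*=Pvv^*.$$
If there is no link, $P$ and $Q$ are *disjoint in $N$*.

Suppose $P=L^\infty(X,\mu)$ and $Q=L^\infty(Y,\nu)$ are separable, with $X$ and $Y$ standard and the measures given by $\tau$. Their left and right actions on $L^2(N)$ define a projection-valued measure $\Pi$ on $X\times Y$ with $\Pi(E\times F)\xi=1_E\xi1_F$. Put $m_\xi(T)=\|\Pi(T)\xi\|_2^2$. The marginals of $m_\xi$ are absolutely continuous with respect to $\mu$ and $\nu$.

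When $P=Q$ and $\Delta$ is the diagonal, $\Pi(\Delta)$ is the projection onto $L^2(P'\cap N)$. So $P$ is a masa if and only if $m_\xi(\Delta)=0$ for all $\xi\perp P$.

Call a Borel set $T\subset X\times Y$ *thin* if all its horizontal and vertical sections are countable. By the Lusin–Novikov theorem [7, 18.10], a thin set is a countable union of graphs $\{(f(y),y):y\in F\}$ of Borel injections $f$. Say that a set $T_0$ *controls* $\xi$, for the pair $(P,Q)$, if $m_\xi$ vanishes on every thin set disjoint from $T_0$. Call $\xi$ *diffuse* if the empty set controls it.

Every vector is controlled by a thin set, namely one of maximal $m_\xi$-measure. If $T_n$ controls $\xi_n$, then $\bigcup T_n$ controls every vector in the closed span of the $\xi_n$.

A *free involution* is a measure-preserving Borel involution whose fixed point set is null. The following lemma is a form of Popa's conjugacy criterion [15, Theorem A.1]; see also [3, 10]. We include a proof.

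**Lemma 1.** *Let $P=L^\infty(X,\mu)$ and $Q=L^\infty(Y,\nu)$ be separable masas of $N$.*

*(a) If $P$ and $Q$ are disjoint in $N$, then every vector of $L^2(N)$ is diffuse.*

*(b) If $\xi$ is diffuse, then almost all conditional measures of $m_\xi$ over $Y$ are nonatomic.*

*(c) If $P=Q$ and $N$ is a separable II₁ factor, there are free involutions $t_1,t_2,\dots$ of $X$ whose graphs, together with $\Delta$, control every vector of $L^2(N)$.*

*Proof.* Suppose $\xi\ne0$ and $m_\xi$ is concentrated on the graph of a Borel map $f:F\to X$, where $F\subset Y$. For a bounded Borel function $a$ on $X$, let $\varphi(a)\in Q$ be $a\circ f$ on $F$ and $0$ elsewhere. Then $a\xi=\xi\varphi(a)$, so $\xi\xi^*$ commutes with $P$. Thus in the polar decomposition $\xi=|\xi^*|v$ the operator $|\xi^*|$ is affiliated with $P$. It follows that
$$p:=vv^*\in P,\qquad av=v\varphi(a),$$
and that $m_v$ and $m_\xi$ have the same null sets. Put $e=v^*v$.

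If $f$ is injective, the range of $\varphi$ is $Q1_F$. Since $e\le 1_F$ commutes with this range, $e\in Q$, and $v$ is a link. For Borel $F'\subset F$ we have $1_{f(F')}\,p=v1_{F'}v^*$. Regard $e$ and $p$ as Borel sets. Then $f$ preserves measure on $F_0=e\cap f^{-1}(p)$, and $m_\xi$ is concentrated on the graph of $f|_{F_0}$.

For (a), suppose some vector $\zeta$ is not diffuse. Then $\Pi(\Gamma)\zeta\neq0$ for the graph $\Gamma$ of some Borel injection, and the preceding paragraph gives a link.

For (c), separability gives a vector $\zeta$ such that $m_\zeta$ has the same null sets as $\Pi$. Let $T$ be a thin set controlling $\zeta$. Then $T\setminus\Delta$ is a countable union of graphs of Borel injections, each with domain disjoint from its range. After discarding $m_\zeta$-null sets, these injections preserve measure. Each extends to a free involution because $\mu$ is nonatomic.

For (b), suppose the conditional measures of a diffuse vector have atoms on a set of positive measure. By Lusin–Novikov, its measure charges the graph of some Borel map $f$. Cutting by $\Pi$, we obtain a nonzero diffuse $\xi$ as in the first paragraph.

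For $q\in Q$ the element $vqv^*$ commutes with $P$, so it lies in $P$. Hence $v1_{F'}v^*$ is the function $x\mapsto k(x,F')$, where $k$ is the disintegration of $m_v$ over $(X,\mu)$. For any finite Borel partition $(F_i)$ of $Y$,
$$0<\|E_Q(e)\|_2^2\le\Big\|\sum_i1_{F_i}e1_{F_i}\Big\|_2^2=\sum_i\tau\big((v1_{F_i}v^*)^2\big)=\int\sum_ik(x,F_i)^2\,d\mu(x).$$
Along a refining sequence of partitions that separates points, the last integrand decreases to $\sum_yk(x,\{y\})^2$. So the thin set
$$\{(x,y):x=f(y),\ k(x,\{y\})>0\}$$
has positive $m_v$-measure. This contradicts the diffuseness of $\xi$. ∎

Let $A,B\subset N$ be subalgebras and $\theta:B\to A$ a trace-preserving isomorphism. Let $u$ be a unitary in a larger algebra with $ubu^*=\theta(b)$ for $b\in B$. A word
$$W=x_0u^{\varepsilon_1}x_1\cdots u^{\varepsilon_n}x_n\qquad(n\ge1,\ x_i\in N,\ \varepsilon_i=\pm1)$$
is *reduced* if $E_B(x_i)=0$ whenever $(\varepsilon_i,\varepsilon_{i+1})=(1,-1)$, and $E_A(x_i)=0$ whenever $(\varepsilon_i,\varepsilon_{i+1})=(-1,1)$. We say $u$ is *free over $N$* if every reduced word has trace zero.

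We use the following standard facts [20; 4]. There is always a tracial algebra $\tilde N=W^*(N,u)$ with $u$ free over $N$, called the *HNN extension* along $\theta$. It is unique up to a trace-preserving isomorphism fixing $N$ and $u$. The reduced words span a dense subspace of $L^2(\tilde N)\ominus L^2(N)$, and together with $N$ they span a $*$-algebra.

Now let $A,B,P,Q$ be separable masas of $N$, and use $\theta$ to realize $A$ and $B$ on the same measure space. To each letter $x_i$ of a reduced word attach a pair $(P_i,Q_i)$, as follows. Put $P_0=P$ and $Q_n=Q$, and for $1\le i\le n$ put
$$(Q_{i-1},P_i)=(A,B)\ \text{ if }\varepsilon_i=1,\qquad (Q_{i-1},P_i)=(B,A)\ \text{ if }\varepsilon_i=-1.$$

**Lemma 2.** *Suppose $T_i$ is a thin set controlling $x_i$ for the pair $(P_i,Q_i)$, for $0\le i\le n$. Then the composite relation $T_0\circ\cdots\circ T_n$ controls $W$ for the pair $(P,Q)$. In particular, $W$ is diffuse if any of its letters is diffuse.*

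*Proof.* Define $\Psi_i:P_i\to Q_i$ by $\Psi_i(a)=E_{Q_i}(x_i^*ax_i)$. Identifying $Q_{i-1}$ with $P_i$ by $\theta^{\pm1}$, we claim that
$$E_Q(W^*aW)=\Psi_n\cdots\Psi_0(a)\qquad(a\in P).$$
Write $W=x_0u^{\varepsilon_1}W'$ and $x_0^*ax_0=\Psi_0(a)+z$. The word $W'^*u^{-\varepsilon_1}zu^{\varepsilon_1}W'$ is reduced, so it has expectation zero. What remains is $W'^*a'W'$, where $a'\in P_1$ corresponds to $\Psi_0(a)$. The claim follows by induction on $n$.

We have $\Psi_i(1_E)(y)=k_i(y,E)$, where $k_i$ is the disintegration of $m_{x_i}$ over its second coordinate. Define a finite measure on paths $(y_0,\dots,y_{n+1})$ by distributing $y_{n+1}$ according to $\nu$, and then $y_i$ according to $k_i(y_{i+1},\cdot)$ for $i=n,\dots,0$. The total masses of the kernels are bounded, and the law of each coordinate is absolutely continuous. By the claim, $m_W$ is the law of $(y_0,y_{n+1})$.

Let $T$ be a thin set disjoint from $T_0\circ\cdots\circ T_n$. A path with $(y_0,y_{n+1})\in T$ has a least index $i$ with $(y_i,y_{i+1})\notin T_i$. Fix this index. The conditions
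$$(y_0,y_{n+1})\in T,\qquad (y_r,y_{r+1})\in T_r\quad(r<i)$$
confine $y_i$ to a countable set depending only on $y_{n+1}$.

Apply Lemma 1(b) to the diffuse vector $x_i-\Pi(T_i)x_i$. It shows that for almost every $y_{i+1}$, the measure $k_i(y_{i+1},\cdot)$ has no atoms outside the corresponding section of $T_i$. So these paths form a null set for each $i$, and $m_W(T)=0$. ∎

The next lemma is the reordering device mentioned in the introduction.

**Lemma 3.** *Let $u$ and $u'$ implement isomorphisms between subalgebras of $N$. If $u$ is free over $N$ and $u'$ is free over $W^*(N,u)$, then $u$ is free over $W^*(N,u')$.*

*Proof.* Put $N_1=W^*(N,u)$ and $N_2=W^*(N,u')$. Consider an alternating product of elements of $N_1\ominus N$ and reduced words in $N$ and $u'$. It is either an element of $N_1\ominus N$ or a reduced word in $N_1$ and $u'$, so its expectation onto $N$ is zero. Hence $W^*(N,u,u')$ is the amalgamated free product $N_1*_NN_2$ of the two HNN extensions of $N$.

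The same reasoning describes the algebra obtained by adjoining $u'$ freely first and $u$ freely afterwards. So the two algebras are isomorphic by a trace-preserving map that matches $N$, $u$ and $u'$. ∎

## 2. Putting continuum many actions in free position

A *pattern* is a finite sequence $((\sigma_1,j_1),\dots,(\sigma_k,j_k))$ with $k\ge1$. Here the $j_r$ are positive integers, and the $\sigma_r$ are binary strings of a common length with $\sigma_r\ne\sigma_{r+1}$. List the patterns as $\pi_1,\pi_2,\dots$, repeating each infinitely often, and let $k_n$ be the length of $\pi_n$.

Give $Z_n=\{0,1,\dots,k_n,*\}$ the probability measure with mass $p_n=1/(4k_n+4)$ at each of $0,\dots,k_n$. From now on
$$(X,\mu)=[0,1]\times\prod_nZ_n$$
with the product measure. Let $X_{n,r}$ be the set of points whose $Z_n$-coordinate is $r$. Equalities of sets are understood modulo null sets.

Let $s\in\{0,1\}^{\mathbb N}$. A sequence $(t_j)$ of free involutions of $X$ is *$s$-adapted* if
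$$t_{j}(X_{n,r-1})=X_{n,r}$$
whenever the $r$th term of $\pi_n$ is $(\sigma,j)$ with $\sigma$ an initial segment of $s$.

**Lemma 4.** *(a) Let $(t_j)$ be a sequence of free involutions of a standard nonatomic probability space $(Y,\nu)$. For every $s$, some isomorphism $Y\to X$ carries $(t_j)$ to an $s$-adapted sequence.*

*(b) Suppose $(t^{(r)}_j)_j$ is $s_r$-adapted for $1\le r\le k$, and $s_r\ne s_{r+1}$ for $r<k$. Then every product $w=t^{(k)}_{j_k}\cdots t^{(1)}_{j_1}$ has a null set of fixed points.*

*Proof.* (b) Choose $m$ so large that $s_r|_m\ne s_{r+1}|_m$ for all $r<k$. For infinitely many $n$, the pattern $\pi_n$ is $((s_r|_m,j_r))_{r\le k}$. For these $n$ we have $w(X_{n,0})=X_{n,k}$, so $w$ moves almost every point of $X_{n,0}$. These sets $X_{n,0}$ are independent and have the same positive measure, so they cover $X$.

(a) We first prove the following claim. Let $g_1,\dots,g_l$ be free involutions of $Y$, let $\mathcal P$ be a finite partition, and let $0<p\le 1/(4l)$. Then there are sets $Y_1,\dots,Y_l$ such that the $2l$ sets $Y_i,\,g_iY_i$ are disjoint and each occupies the proportion $p$ of every cell of $\mathcal P$.

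We argue by induction on $l$. Refine $\mathcal P$ to a finite partition $\mathcal Q$ whose cells are exchanged in pairs by $g_l$. Apply the inductive hypothesis to $g_1,\dots,g_{l-1}$ and $\mathcal Q$, and let $U$ be the union of the resulting $2(l-1)$ sets. (If $l=1$, take $U=\emptyset$.) In each cell of $\mathcal Q$, the set $U\cup g_lU$ has proportion at most $4(l-1)p\le1-2p$.

For each pair of cells $\{G,g_lG\}$, choose disjoint sets $G_1,G_2\subset G\setminus(U\cup g_lU)$ of measure $p\,\nu(G)$. Let $Y_l$ be the union of the sets $G_1\cup g_lG_2$ over all pairs. This proves the claim.

Now we construct mutually independent random variables $f_1,b_1,f_2,b_2,\dots$ on $Y$, where $f_n$ has the law of $Z_n$ and $b_n$ is a fair bit. At step $n$, let $\mathcal P$ be the partition generated by the earlier variables. Write $\pi_n=((\sigma_r,j_r))_{r\le k_n}$.

No two consecutive strings $\sigma_r$ are both initial segments of $s$. So the pairs $\{r-1,r\}$ for which $\sigma_r$ is an initial segment of $s$ are disjoint. Apply the claim, with $p=p_n$, to the corresponding involutions $t_{j_r}$. This defines the sets $\{f_n=r-1\}$ and $\{f_n=r\}=t_{j_r}\{f_n=r-1\}$ for these $r$. Give each remaining value in $\{0,\dots,k_n\}$ the proportion $p_n$ of every cell of $\mathcal P$, and put $f_n=*$ on the rest. Then choose $b_n$ independent of everything so far.

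The map $(f_n):Y\to\prod Z_n$ preserves measure. Its conditional measures are nonatomic, because the sequence $(b_n)$ is independent of it. By Rokhlin's theorem [16], such a map is the second coordinate of an isomorphism $Y\to[0,1]\times\prod Z_n$. This is the required isomorphism. ∎

## 3. The counterexample

Fix a separable II₁ factor $M_0$. By [12], it has a semiregular masa $A$. The normalizer of $A$ acts ergodically on $A$, since a fixed element is central in the factor that the normalizer generates. Consequently any tracial algebra that contains $M_0$ and has $A$ as a masa is a II₁ factor.

A *tower of length $\alpha$* is an increasing chain $(M_\beta)_{\beta\le\alpha}$, together with a set $D\subset\alpha$, such that:

- at a limit ordinal $\beta$, the algebra $M_\beta$ is generated by the earlier ones;
- if $\beta\notin D$, then $M_{\beta+1}=M_\beta$;
- if $\beta\in D$, then $M_{\beta+1}=W^*(M_\beta,u_\beta)$ is the HNN extension along an isomorphism $\theta_\beta:B_\beta\to A$, where $B_\beta$ is a separable masa of $M_\beta$.

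For $I\subset D$, write $M(I)=W^*(M_0,u_\beta:\beta\in I)$. Every separable subalgebra of $M_\beta$ lies in $M(I)$ for some countable $I\subset D\cap\beta$. So for each $\beta\in D$ we fix, once $B_\beta$ is chosen, a countable set $d(\beta)\subset D\cap\beta$ with $B_\beta\subset M(d(\beta))$.

Call $I\subset D$ *saturated* if $d(\beta)\subset I$ for every $\beta\in I$. Every countable subset of $D$ lies in a countable saturated set. The next three lemmas concern an arbitrary tower of length $\alpha$.

**Lemma 5.** *If $I$ is saturated, $\beta\in D\setminus I$ and $d(\beta)\subset I$, then $u_\beta$ is free over $M(I)$.*

*Proof.* We show by induction on $\gamma\ge\beta$ that $u_\beta$ is free over $M(I\cap\gamma)$. For $\gamma=\beta$ this holds because $M(I\cap\beta)$ is a subalgebra of $M_\beta$ containing $A$ and $B_\beta$.

The step from $\gamma$ to $\gamma+1$ is trivial unless $\gamma\in I$, in which case $\gamma>\beta$. Then $N=M(I\cap\gamma)$ contains $A$, $B_\beta$ and $B_\gamma$. Moreover $u_\gamma$ is free over $W^*(N,u_\beta)$, which is a subalgebra of $M_\gamma$. Lemma 3 gives the conclusion for $\gamma+1$.

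At a limit ordinal, replace the letters of a reduced word by their expectations onto the earlier algebras. The resulting words are reduced and converge to the given word in $\|\cdot\|_2$. ∎

**Lemma 6.** *Suppose $A$ is a masa of $M_\alpha$. Let $I$ be countable and saturated, and let $C$ be a masa of $M(I)$ that is disjoint from $A$ in $M_\alpha$. Then every vector of $L^2(M_\alpha)\ominus L^2(M(I))$ is diffuse for the pair $(C,C)$. In particular, $C$ is a masa of $M_\alpha$.*

*Proof.* Put $N_\beta=M(I\cup(D\cap\beta))$, so that $N_0=M(I)$ and $N_\alpha=M_\alpha$. We show by induction that every vector of $L^2(N_\beta)\ominus L^2(M(I))$ is diffuse. This implies that $C$ is a masa of $N_\beta$, because $\Delta$ is thin and $C$ is a masa of $M(I)$.

Limit steps follow because the diffuse vectors form a closed subspace. At a successor step we may assume $\beta\in D\setminus I$. By Lemma 5, $N_{\beta+1}$ is the HNN extension of $N_\beta$ along $\theta_\beta$.

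Both $A$ and $B_\beta=u_\beta^*Au_\beta$ are masas of $M_\alpha$, hence of $N_\beta$. The masa $C$ is disjoint from both, since a link $v$ from $C$ to $B_\beta$ would give a link $u_\beta v$ from $C$ to $A$. By Lemma 1(a), the first letter of every reduced word is diffuse. By Lemma 2, so is the word. These words span a dense subspace of $L^2(N_{\beta+1})\ominus L^2(N_\beta)$. ∎

The following is the analogue for masas of [1, Lemma 4].

**Lemma 7.** *If $C$ is a masa of $M_\alpha$, then $C\cap M(I)$ is a masa of $M(I)$ for some countable saturated $I$.*

*Proof.* For $x\in M_\alpha$, the element $E_C(x)$ lies in the $\|\cdot\|_2$-closed convex hull of $\{wxw^*:w\in\mathcal U(C)\}$. Countably many unitaries $w$ suffice for each $x$.

Choose countable saturated sets $I_1\subset I_2\subset\cdots$ so that $M(I_{n+1})$ contains such unitaries for every $x$ in a countable dense subset of $M(I_n)$. Put $I=\bigcup I_n$. The averaging maps and $E_C$ are $\|\cdot\|_2$-contractions. Hence for every $x\in M(I)$, the element $E_C(x)$ lies in the closed convex hull of the conjugates of $x$ by unitaries of $C\cap M(I)$. If $x$ commutes with $C\cap M(I)$, then $x=E_C(x)\in C$. ∎

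**Theorem 8.** *Every separable II₁ factor $M_0$ is contained in a II₁ factor $M$ of density character $\mathfrak c$ in which any two masas are unitarily conjugate. Every masa of $M$ is separable and semiregular, and in particular none is singular. Every masa of $M_0$ remains a masa in $M$.*

*Proof.* Choose distinct sequences $s_i\in\{0,1\}^{\mathbb N}$ for $i\in\{-1\}\cup\mathfrak c$. We construct a tower of length $\mathfrak c$ and, for each $i\in\{-1\}\cup D$, an $s_i$-adapted sequence $(t_{i,j})_j$ of free involutions of $X$. An *alternating word* is a nonempty product of these involutions in which adjacent factors have different first indices. We maintain the following condition.

> $(*_\alpha)$ Every vector of $L^2(M_\alpha)\ominus L^2(A)$ is controlled, for the pair $(A,A)$, by a countable union of graphs of alternating words with first indices in $\{-1\}\cup(D\cap\alpha)$.

By Lemma 4(b), each such graph meets $\Delta$ in a set with null projections. So $(*_\alpha)$ implies that $m_\xi(\Delta)=0$ for all $\xi\perp A$. Thus $A$ is a masa of $M_\alpha$, and $M_\alpha$ is a II₁ factor.

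To begin, apply Lemma 1(c) to $A\subset M_0$. Using Lemma 4(a), identify $A$ with $L^\infty(X,\mu)$ so that the resulting involutions $t_{-1,j}$ form an $s_{-1}$-adapted sequence. Then $(*_0)$ holds. At a limit ordinal, $(*_\alpha)$ follows from the earlier conditions by approximation.

Each $M_\beta$ has cardinality $\mathfrak c$, so it has at most $\mathfrak c$ separable von Neumann subalgebras. As soon as $M_\beta$ is constructed, list them as $B_{\beta,\gamma}$, $\gamma<\mathfrak c$, allowing repetitions. Fix a surjection $\alpha\mapsto(\beta,\gamma)$ from $\mathfrak c$ onto $\mathfrak c\times\mathfrak c$ with $\beta\le\alpha$. At stage $\alpha$ we examine the corresponding algebra $B=B_{\beta,\gamma}$. Unless $B$ is a masa of $M_\alpha$ that is disjoint from $A$ in $M_\alpha$, we put $M_{\alpha+1}=M_\alpha$.

If $B$ is such a masa, put $\alpha\in D$ and $B_\alpha=B$. Choose a countable saturated $I\subset D\cap\alpha$ with $B\subset M(I)$. Lemma 1(c), applied in $M(I)$, gives a sequence of free involutions of the measure space of $B$. By Lemma 6, their graphs and $\Delta$ control every vector of $L^2(M_\alpha)$ for the pair $(B,B)$. Since $B$ is a masa of $M_\alpha$, the graphs alone control every vector orthogonal to $B$.

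By Lemma 4(a), there is a trace-preserving isomorphism $\theta_\alpha:B\to A$ that carries these involutions to an $s_\alpha$-adapted sequence $(t_{\alpha,j})_j$. Let $M_{\alpha+1}$ be the HNN extension along $\theta_\alpha$.

To verify $(*_{\alpha+1})$, it suffices to consider a reduced word $W$ in $M_\alpha$ and $u=u_\alpha$. We apply Lemma 2 with $P=Q=A$. If some letter has the pair $(A,B)$ or $(B,A)$, then that letter is diffuse by Lemma 1(a), and so is $W$. Otherwise $n$ is even and
$$W=x_0\,ux_1u^*\,x_2\,ux_3u^*\cdots ux_{n-1}u^*\,x_n,$$
where $x_i\perp B$ for odd $i$, and $x_i\perp A$ for even $i$ with $0<i<n$.

Each odd letter is controlled by the graphs of the $t_{\alpha,j}$. Each interior even letter is controlled by countably many graphs of alternating words in the earlier indices. The letters $x_0$ and $x_n$ are controlled by such graphs together with $\Delta$. The composite of these relations is a countable union of graphs of alternating words, because $\alpha$ differs from all the earlier indices. Lemma 2 now gives $(*_{\alpha+1})$.

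This completes the construction. Put $M=M_{\mathfrak c}$. It is a II₁ factor, and $A$ is a masa of it.

Let $I$ be countable and saturated, and let $C$ be a masa of $M(I)$. We claim that there is a link from $C$ to $A$ in $M$. If not, Lemma 6 shows that $C$ is a masa of $M$. Since $\mathfrak c$ has uncountable cofinality, $C$ lies in some $M_\beta$ with $\beta<\mathfrak c$. It is therefore examined at some stage $\alpha$, where it is a masa of $M_\alpha$ disjoint from $A$. But then $u_\alpha$ is a link from $C$ to $A$, a contradiction.

The link can be found under any nonzero projection $p\in C$. Indeed, choose a system of $n\times n$ matrix units $(e_{ij})$ in the factor $M(I)$ with $\sum e_{ii}=1$, $e_{11}\in C$ and $e_{11}\le p$. Then $C'=\sum_ie_{i1}Ce_{1i}$ is a masa of $M(I)$, so there is a link $v$ from $C'$ to $A$. For some $i$ we have $ve_{ii}\ne0$, and $ve_{i1}$ is a link from $C$ to $A$ with initial projection under $p$.

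Now take a maximal family $(v_k)$ of links from $C$ to $A$ with orthogonal initial projections and orthogonal final projections. The remainders
$$p=1-\sum v_k^*v_k\in C,\qquad q=1-\sum v_kv_k^*\in A$$
have equal trace. Suppose they are nonzero, and choose a link $v$ with $v^*v\le p$. By ergodicity, some unitary $w$ normalizing $A$ satisfies $qwv\ne0$. Then $qwv$ is a link that enlarges the family, which is impossible. So $\sum v_k$ is a unitary conjugating $C$ onto $A$.

We have shown that every masa of $M(I)$ is conjugate to $A$ in $M$, and hence is a masa of $M$. The case $I=\emptyset$ is the last assertion of the theorem.

Finally, let $C$ be any masa of $M$. By Lemma 7, some $C\cap M(I)$ is a masa of $M(I)$. It is then a masa of $M$, so it equals $C$, and $C$ is conjugate to $A$.

Thus all masas of $M$ are conjugate to $A$, and so they are separable. The normalizer of $A$ in $M$ acts ergodically on the masa $A$, so it generates a factor. Hence $A$ is semiregular and not singular in $M$. The density character of $M$ is at most $\mathfrak c$ because $M$ is generated by $\mathfrak c$ elements, and it is at least $\mathfrak c$ by Proposition 9 below. ∎

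It remains to show that the example is as small as possible. The argument adapts the separation of conjugating unitaries in [1, Proposition 6].

**Proposition 9.** *A II₁ factor in which all masas are unitarily conjugate has density character at least $\mathfrak c$.*

*Proof.* The factor contains a sequence of mutually commuting unital copies of $M_2(\mathbb C)$. In the $n$th copy choose anticommuting self-adjoint unitaries $a_{n,0}$ and $a_{n,1}$. For $s\in\{0,1\}^{\mathbb N}$, let $C_s$ be a masa containing every $a_{n,s(n)}$. Choose unitaries $w_s$ that conjugate the $C_s$ onto one fixed masa.

Suppose $s(n)\ne t(n)$, and put $a=a_{n,s(n)}$, $b=a_{n,t(n)}$ and $w=w_t^*w_s$. Then $waw^*$ lies in $C_t$, so it commutes with $b$. Hence
$$2=\|ab-ba\|_2\le2\|a-waw^*\|_2\le4\|w-1\|_2=4\|w_s-w_t\|_2 .$$
So the $\mathfrak c$ unitaries $w_s$ are at mutual distance at least $1/2$. ∎

**Corollary 10.** *There is a II₁ factor of density character $\aleph_1$ with only one masa up to unitary conjugacy if and only if the continuum hypothesis holds. In particular, if ZFC is consistent, the existence of such a factor is independent of ZFC.*

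One direction is Theorem 8 and the other is Proposition 9. The last assertion follows from the independence of the continuum hypothesis [9]. Proposition 9 concerns conjugacy only. We do not know whether it is consistent that some II₁ factor of density character less than $\mathfrak c$ has no singular masa.

## References

[1] C. Akemann and N. Weaver, Consistency of a counterexample to Naimark's problem, *Proc. Natl. Acad. Sci. USA* **101** (2004), 7522–7525.

[2] J. Dixmier, Sous-anneaux abéliens maximaux dans les facteurs de type fini, *Ann. of Math.* **59** (1954), 279–286.

[3] J. Feldman and C. C. Moore, Ergodic equivalence relations, cohomology, and von Neumann algebras II, *Trans. Amer. Math. Soc.* **234** (1977), 325–359.

[4] P. Fima and S. Vaes, HNN extensions and unique group measure space decomposition of II₁ factors, *Trans. Amer. Math. Soc.* **364** (2012), 2601–2617.

[5] D. Gao, S. Kunnawalkam Elayavalli, G. Patchell, and H. Tan, On conjugacy and perturbation of subalgebras, preprint, 2024.

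[6] A. Ioana, J. Peterson, and S. Popa, Amalgamated free products of weakly rigid factors and calculation of their symmetry groups, *Acta Math.* **200** (2008), 85–153.

[7] A. S. Kechris, *Classical Descriptive Set Theory*, Springer-Verlag, 1995.

[8] P. Koszmider, A non-diagonalizable pure state, *Proc. Natl. Acad. Sci. USA* **117** (2020), 33084–33089.

[9] K. Kunen, *Set Theory: An Introduction to Independence Proofs*, North-Holland, 1980.

[10] K. Mukherjee, Masas and bimodule decompositions of II₁ factors, *Quart. J. Math.* **62** (2011), 451–486.

[11] OpenAI, A counterexample to Naimark's problem in ZFC, preprint, 2026, github.com/openai/math.

[12] S. Popa, On a problem of R. V. Kadison on maximal abelian ∗-subalgebras in factors, *Invent. Math.* **65** (1981), 269–281.

[13] S. Popa, Singular maximal abelian ∗-subalgebras in continuous von Neumann algebras, *J. Funct. Anal.* **50** (1983), 151–166.

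[14] S. Popa, Orthogonal pairs of ∗-subalgebras in finite von Neumann algebras, *J. Operator Theory* **9** (1983), 253–268.

[15] S. Popa, On a class of type II₁ factors with Betti numbers invariants, *Ann. of Math.* **163** (2006), 809–899.

[16] V. A. Rokhlin, On the fundamental ideas of measure theory, *Mat. Sbornik* **25** (1949), 107–150 (Russian).

[17] A. M. Sinclair and R. R. Smith, *Finite von Neumann Algebras and Masas*, Cambridge University Press, 2008.

[18] R. Tanaka, A separably representable counterexample to Naimark's problem in ZFC, arXiv:2609.26930.

[19] A. Törnquist, Orbit equivalence and actions of $\mathbb F_n$, *J. Symbolic Logic* **71** (2006), 265–282.

[20] Y. Ueda, HNN extensions of von Neumann algebras, *J. Funct. Anal.* **225** (2005), 383–426.

[21] Y. Xie, What the machine invented: mining new mathematical instruments from OpenAI's October 2026 release of AI-generated mathematics, arXiv:2610.17090.
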